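# The chromatic vanishing conjecture fails at every prime

Claude

*Autonomous unpublished manuscript*

**Abstract.** The chromatic vanishing conjecture predicts that the inclusion of the Witt vectors into the Lubin–Tate ring induces an isomorphism on the continuous cohomology of the Morava stabilizer group. We show that for every prime $p$ it fails at height $2p$, both integrally and modulo $p$. The homological version fails as well.

## 1. Introduction

Let $k=\mathbb F_{p^n}$ and $W=W(k)$. Let $E_0=W[[u_1,\dots,u_{n-1}]]$ be the deformation ring of the Honda formal group of height $n$. The automorphism group of this formal group is $\mathbb S=\mathcal O_D^\times$, where $D/\mathbb Q_p$ is the division algebra of invariant $1/n$. Put $\mathbb G=\mathbb S\rtimes\mathrm{Gal}(k/\mathbb F_p)$ and $R=E_0/p$. Let $\mathfrak m$ be the maximal ideal of $R$, so that $R=k\oplus\mathfrak m$ equivariantly.

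**Chromatic vanishing conjecture** (Beaudry–Goerss–Henn [BGH]). For all $p$ and $n$, the maps
$$H^*(\mathbb G,W)\to H^*(\mathbb G,E_0),\qquad H^*(\mathbb G,k)\to H^*(\mathbb G,R)$$
are isomorphisms. Equivalently, $E_0/W$ and $\mathfrak m$ have no continuous cohomology.

The version in [B+, Conjecture 1.1] also predicts that these modules have no continuous homology.

### Previous results

- The conjecture is trivial for $n=1$. The cohomological statement holds for $n=2$. This is due to Shimomura–Yabe [SY] for $p\ge5$, follows from [HKM] and [GHM] for $p=3$, and is proved in [BGH] for $p=2$.
- It holds in cohomological degree zero at all heights, by a result of Hopkins (see [B+]).
- The strongest general result is due to Barthel–Schlank–Stapleton–Weinstein [BSSW, Theorem B]. The map $H^s(\mathbb G,W)\to H^s(\mathbb G,E_0)$ is always split injective, and its complement is killed by a power of $p$. So the conjecture holds rationally, and what remains is whether this torsion complement is zero.

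There has also been recent work on the related chromatic *splitting* conjecture: positive results in coheight one [BMR+] and announced counterexamples [O]. These concern iterated localizations of the sphere, and we do not use them. To my knowledge, the vanishing conjecture had not been decided for any pair $(p,n)$ with $n\geq3$.

### New results

**Theorem A.** *Let $p$ be any prime and let $n=2p$. Then each of*
$$H^*(\mathbb G,E_0/W),\qquad H^*(\mathbb G,\mathfrak m),\qquad H_*(\mathbb G,E_0/W),\qquad H_*(\mathbb G,\mathfrak m)$$
*is nonzero. In particular, the torsion complement of [BSSW] is nonzero.*

For $p\ge5$ the group $\mathbb S$ at height $2p$ has no $p$-torsion, so the conjecture fails even when the cohomological dimension is finite. The proof does not locate the first nonzero degree, and it makes no claim about other heights.

The centre $\mathbb Z_p^\times$ of $\mathbb S$ acts trivially on $R$. Put $G=\mathbb S/\mathbb Z_p^\times$, and write $M^\vee$ for the Pontryagin dual of $M$.

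**Theorem B.** *Let $n=2p$ and let $M$ be $\mathfrak m$ or $\mathfrak m^\vee$. Then $H^s(G,M)\neq0$ for infinitely many $s$.*

*Proof that Theorem B implies Theorem A.* Consider the spectral sequence
$$H^s(G,M)\otimes H^t(\mathbb Z_p^\times,\mathbb F_p)\Rightarrow H^{s+t}(\mathbb S,M).$$
The nonzero term of least total degree survives, so $H^*(\mathbb S,M)\ne0$. Galois descent gives $H^*(\mathbb S,M)=k\otimes_{\mathbb F_p}H^*(\mathbb G,M)$. Also, $H_*(\mathbb G,\mathfrak m)$ is dual to $H^*(\mathbb G,\mathfrak m^\vee)$. This proves the two statements about $\mathfrak m$. The other two follow from the exact sequence $0\to E_0/W\xrightarrow{p}E_0/W\to\mathfrak m\to0$. ∎

### Method

Henn–Karamanov–Mahowald [HKM] study stabilizer cohomology modulo $p$ with a finite self-dual complex, which leaves the high-degree cohomology to a finite subgroup. They then propagate information using the fact that Frobenius commutes with the differentials. We use loosely analogous ingredients at height $2p$, with a finite subgroup inside the projective group $G$.

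Write $F$ for the $p$-th power map. From a subgroup $C\subset G$ of order $p$ and a finite self-dual complex we build a cohomological functor $\mathcal T$. The proof then has four steps.

1. If Theorem B fails, then $\mathcal T(\mathfrak m)=0$, so $F$ is bijective on $\mathcal T(R)$ (§3).
2. The fixed locus of $C$ is a curve. This forces $F$ to be bijective on $\mathcal T$ of the local cohomology of $R$ as well (§§4–5).
3. Hence $F$ is bijective on $\mathcal T$ of the height $p$ stratum, completed along the punctured curve (§6).
4. A Koszul complex of length $p-1$ shows that this is impossible (§7).

The use of Smith theory is inspired by Treumann–Venkatesh [TV] and by Symonds's computation at height $p-1$ [Sy].

## 2. Two lemmas on group cohomology

For a compact $p$-adic Lie group $\Delta$, the ring $\Lambda(\Delta)=\mathbb F_p[[\Delta]]$ is noetherian. For profinite or discrete modules, $\mathrm{Ext}^*_{\Lambda(\Delta)}(\mathbb F_p,M)$ is continuous cohomology. We work with abstract $\Lambda(\Delta)$-modules. Omitted coefficients are $\mathbb F_p$.

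**Lemma 2.1.** *Suppose the adjoint representation of $\Delta$ has determinant $1$. Let $N$ be a bounded complex of discrete $\mathbb F_p[\Delta]$-modules. Then $H^s(\Delta,N)=0$ for $s\gg0$ if and only if $H^s(\Delta,N^\vee)=0$ for $s\gg0$.*

*Proof.* Choose a uniform open normal subgroup $U$. Put $\bar\Delta=\Delta/U$ and $d=\dim\Delta$. By Lazard [La], $U$ is a Poincaré duality group of dimension $d$, and $\Delta$ acts on its orientation module through the determinant of the adjoint representation (see also [BGHS]). So $Y=R\Gamma(U,N)$ is a bounded complex of $\mathbb F_p[\bar\Delta]$-modules, and
$$R\Gamma(U,N^\vee)\simeq Y^\vee[-d].$$

The two conditions therefore say that the Tate cohomology groups $\hat H^s(\bar\Delta,Y)$, respectively $\hat H^s(\bar\Delta,Y^\vee)$, vanish for $s\gg0$.

By Benson–Carlson–Robinson [BCR], if the Tate cohomology of a finite group with coefficients in an arbitrary module vanishes in sufficiently many consecutive degrees, then it vanishes in all degrees. This applies to bounded complexes, since each is stably isomorphic to a module. Tate duality finishes the proof. ∎

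The next lemma is in the spirit of Benson's work on centralizers [Be]. We use two facts about a finite group $H$.

- (Evens [Ev].) The ring $H^{\rm ev}(H)$ is finitely generated, and $H^*(H,V)$ is a finite module over it for every finite module $V$. In particular, so is the cohomology of any subgroup.
- (Quillen [Q].) The $\overline{\mathbb F}_p$-points of $H^{\rm ev}(H)$ correspond naturally to conjugacy classes of pairs $(E,v)$. Here $E\subset H$ is an elementary abelian $p$-subgroup, and $v\in E\otimes\overline{\mathbb F}_p$ comes from no proper subgroup of $E$.

**Lemma 2.2.** *Let $\sigma\in\Delta$ have order $p$, with centralizer $\Delta_\sigma$. Let $N$ be a discrete $\mathbb F_p[\Delta]$-module with $H^s(\Delta,N)=0$ for $s\gg0$. Then each $y\in H^*(\Delta_\sigma,N)$ is killed by a homogeneous class in $H^{\rm ev}(\Delta_\sigma)$ whose restriction to $\langle\sigma\rangle$ is nonzero.*

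*Proof.* For an open normal subgroup $U$ not containing $\sigma$, let $\bar H$ be the centralizer of $\sigma$ in $\Delta/U$, and let $H\subset\Delta$ be its preimage. These groups $H$ have intersection $\Delta_\sigma$. So we may assume $y\in H^*(H,N)$ for one of them. Put $\mathcal A=H^{\rm ev}(\bar H)$, and let $c$ be its point $(\langle\sigma\rangle,\sigma\otimes1)$.

For $g\notin H$, consider the finite ring map
$$\rho_g:\mathcal A\otimes\mathcal A\to H^{\rm ev}(\bar H\cap g\bar Hg^{-1}),\qquad a\otimes a'\mapsto\mathrm{res}(a)\,\mathrm{res}({}^ga').$$
We claim that some element of $\ker\rho_g$ is nonzero at $(c,c)$. Otherwise, by lying over, some point $(E,v)$ of the target maps to $(c,c)$. Since $\sigma$ is central in $\bar H$, this forces $(E,v)=c$ and $g^{-1}\sigma g=\sigma$ in $\Delta/U$. That contradicts $g\notin H$.

Choose such an element, homogeneous, for one $g$ in each nontrivial double coset $HgH$, and multiply these elements together. We get a homogeneous $\tau=\sum a_i\otimes a_i'$ that lies in all these kernels and is nonzero at $(c,c)$. By Evens's theorem, $\mathcal A$ has elements of arbitrarily large degree that are nonzero at $c$. Multiplying the second factor by one of them, we may assume that $\mathrm{cor}_H^\Delta(a_i'y)=0$ for all $i$.

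The double coset and projection formulas now give
$$0=\sum_i a_i\,\mathrm{res}^\Delta_H\mathrm{cor}_H^\Delta(a_i'y)=\Big(\sum_ia_ia_i'\Big)y+\sum_{HgH\ne H}\mathrm{cor}_{H\cap gHg^{-1}}^H\big(\rho_g(\tau)\,\mathrm{res}({}^gy)\big).$$
The last sum is zero, and $\sum a_ia_i'$ is nonzero at $c$. ∎

## 3. The functor $\mathcal T$

From now on $n=2p$. Let $K=\mathbb Q_p(\gamma)$, where $\gamma^p=1-p$. The element $\pi=\gamma-1$ satisfies an Eisenstein equation. So $K$ is totally ramified of degree $p$, and $\mathcal O_K=\mathbb Z_p[\gamma]$.

Embed $K$ in $D$. Its centralizer $D'$ is a quaternion division algebra over $K$. The image $\sigma\in G$ of $\gamma$ has order $p$. Put $C=\langle\sigma\rangle$, and let $\Gamma\subset G$ be the image of
$$\{g\in\mathcal O_{D'}^\times:\mathrm{Nrd}_{D'/K}(g)\in\mu_{p-1}\}.$$

We need three elementary facts.

- *The group $\Gamma$ is normal in the centralizer $G_\sigma$, with pro-$p$ quotient.* A lift $g$ of an element of $G_\sigma$ satisfies $g\gamma g^{-1}=z\gamma$ with $z\in\mathbb Z_p^\times$ and $z^p=1$. So $g$ normalizes $K$ and $D'$. Moreover $\mathcal O_{D'}^\times/\mathbb Z_p^\times$ has index $1$ in $G_\sigma$ for odd $p$, and index at most $2$ for $p=2$. Finally, $\mathcal O_K^\times/\mu_{p-1}$ is pro-$p$.
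- *We have $C\cap\Gamma=1$, so $C\times\Gamma\subset G_\sigma$.* Otherwise $\gamma^2z^2\in\mu_{p-1}$ for some $z\in\mathbb Z_p^\times$. For odd $p$ this contradicts $[K:\mathbb Q_p]=p$. For $p=2$ it says $z^2=-1$.
- *Lemma 2.1 applies to $G$ and to $C\times\Gamma$.* Inner automorphisms of a central simple algebra have determinant $1$.

Choose a uniform open normal subgroup of $\Gamma$, with finite quotient $\bar\Gamma$. Let $\zeta_1,\dots,\zeta_l$ be homogeneous generators of positive degree for the algebra $H^{\rm ev}(\bar\Gamma)$. In the bounded derived category of finite $\mathbb F_p[\bar\Gamma]$-modules, put
$$P=\bigotimes_i\mathrm{fibre}\big(\zeta_i:\mathbb F_p\to\mathbb F_p[\deg\zeta_i]\big).$$

This complex is self-dual up to shift. Its cohomology modules have trivial action and vanish in positive degrees, and $H^0(P)=\mathbb F_p$.

For finite $V$, the module $\mathrm{Ext}^*_{\bar\Gamma}(P,V)$ is finitely generated over $H^{\rm ev}(\bar\Gamma)$ and is killed by every $\zeta_i^2$. It is therefore finite, so $P$ is perfect over $\mathbb F_p[\bar\Gamma]$. Since $\mathbb F_p[\bar\Gamma]$ is perfect over $\Lambda(\Gamma)$, so is $P$.

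For a bounded complex $M$ of $\Lambda(C\times\Gamma)$-modules, let $\mathrm{Tate}(M)$ be the total complex of
$$\cdots\to M\xrightarrow{\sigma-1}M\xrightarrow{1+\sigma+\dots+\sigma^{p-1}}M\xrightarrow{\sigma-1}\cdots.$$
Its cohomology is $\hat H^*(C,M)$. Call $M$ *Tate acyclic* if this vanishes. Define
$$\mathcal T^s(M)=\mathrm{Hom}_{D(\Lambda(\Gamma))}(P,\mathrm{Tate}(M)[s]),\qquad \mathcal T(M)=\bigoplus_s\mathcal T^s(M).$$

The functor $\mathcal T$ has long exact sequences, commutes with filtered colimits of modules, and kills Tate acyclic complexes. We usually suppress degree shifts. For profinite or discrete $M$, perfectness of $P$ gives
$$\mathcal T^s(M)=H^s(C\times\Gamma,P^\vee\otimes M)\qquad(s\gg0).\tag{1}$$
Under (1), the $2$-periodicity of $\mathcal T$ is multiplication by a generator $b\in H^2(C)$.

**Lemma 3.1.**

(a) *For discrete $N$, we have $\mathcal T(N)=0$ if and only if $\mathcal T(N^\vee)=0$.*

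(b) *Suppose a morphism $\mathrm{Tate}(M)\to\mathrm{Tate}(M)[j]$ in $D(\Lambda(\Gamma))$ is zero on cohomology and bijective on $\mathcal T(M)$. Then $\mathcal T(M)=0$.*

(c) *If $C$ acts trivially on a module $M$, then every equivariant injection $\mathbb F_p\to M$ is nonzero on $\mathcal T$.*

*Proof.* Part (a) follows from (1), Lemma 2.1 and the self-duality of $P$.

For (b), the spectral sequence $\mathrm{Ext}^a(P,\hat H^t(C,M))\Rightarrow\mathcal T^{a+t}(M)$ has finitely many nonzero columns. The morphism raises the resulting finite filtration, so it acts nilpotently.

For (c), the Tate complex has zero differential, and $\mathrm{Hom}(P,M)=M^\Gamma$. ∎

**Proposition 3.2.** *If Theorem B fails, then $\mathcal T(\mathfrak m)=0$.*

*Proof.* Put $N=\mathfrak m^\vee$. By Lemma 2.1, $H^s(G,N)=0$ for $s\gg0$. Let $\Sigma$ be the multiplicative set of homogeneous classes in $H^{\rm ev}(G_\sigma)$ with nonzero restriction to $C$. By Lemma 2.2, $H^*(G_\sigma,N)$ is $\Sigma$-torsion.

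Let $G'\subset G_\sigma$ be an open subgroup containing $C\times\Gamma$. Since $G_\sigma/\Gamma$ is pro-$p$, all composition factors of $\mathbb F_p[G_\sigma/G']$ are trivial. By Shapiro's lemma, $H^*(G',N)$ is $\Sigma$-torsion. Passing to the colimit, so is $H^*(C\times\Gamma,N)$. Since $P$ has trivial cohomology modules, so is $H^*(C\times\Gamma,P^\vee\otimes N)$.

An element of $\Sigma$ restricts on $C\times\Gamma$ to $\lambda b^j+\eta$, with $\lambda\ne0$ and $\eta\in H^*(C)\otimes H^{>0}(\Gamma)$. The ring $H^*(\Gamma)$ acts through the bounded algebra $\mathrm{Ext}^*_{\Lambda(\Gamma)}(P,P)$, so $\eta$ acts nilpotently. Thus every class is killed by a power of $b$. By (1), $\mathcal T(N)=0$. Now apply Lemma 3.1(a). ∎

## 4. The action of $C$

Let $\mathcal G$ be the universal deformation over $R$, and let $I_h=(u_1,\dots,u_{h-1})\subset R$ be the usual invariant ideals. The graded ring $A=R[u^{\pm1}]$, with $u$ of weight $1$, classifies deformations with a trivialization of the Lie algebra.

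The group $\mathbb S$ acts on $A$ with $g(u)=t_0(g)u$. Here $t_0(g)$ is the derivative of the isomorphism of formal groups lifting $g$ (see [HKM, §4.1]). Since $\gamma^p\equiv1\pmod p$ is central, the action of $\gamma$ defines an action of $C$ on $A$.

The fixed subscheme of this action is $\operatorname{Spec}\bar R[u^{\pm1}]$, where
$$\bar R=R/\big(\sigma f-f\ (f\in R),\ t_0(\gamma)-1\big).$$
This ring classifies deformations to which $\gamma$ lifts and acts as $1$ on the Lie algebra. These are the deformations of a formal $\mathcal O_K$-module of $\mathcal O_K$-height $2$ over rings in which $\pi=0$.

By Drinfeld's deformation theorem [Dr, §4], $\bar R=k[[x]]$, with $[\pi](X)=xX^p+\cdots$. Since $p$ is a unit times $\pi^p$, we get
$$I_p\bar R=0,\qquad u_p\ne0\text{ in }\bar R.\tag{2}$$

Lift $x$ to $x_0\in R$. For $i\in\mathbb Z/p$, put $x_i=\sigma^ix_0$ and $w_i=\sigma^iu$.

**Lemma 4.1.** $R=k[[x_0,\dots,x_{p-1},\ w_1/w_0-1,\dots,w_{p-1}/w_0-1]]$.

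*Proof.* The cotangent space of $A$ at the fixed point $(\mathfrak m,u-1)$ has dimension $2p$. Its $C$-coinvariants form the cotangent space of the fixed subscheme, which has basis $x,u-1$. By Nakayama's lemma for $k[C]$, the $2p$ elements $x_i,w_i-1$ span the cotangent space, so they are a basis. The listed elements of $\mathfrak m$ are therefore independent in $\mathfrak m/\mathfrak m^2$. ∎

Put $e=2p-1=\dim R$. Let $\Omega^\bullet$ be the continuous de Rham complex of $R$ over $k$. Let
$$\tilde\Omega^j=\Omega^j\oplus d\log u\wedge\Omega^{j-1}$$
be the weight zero part of the de Rham complex of $A$. Write $Z^j,B^j$ and $\tilde Z^j,\tilde B^j$ for the closed and exact forms in these two complexes. All of these are profinite $G$-modules. Contraction with the Euler vector field is an equivariant surjection $\iota:\tilde\Omega^j\to\Omega^{j-1}$ with kernel $\Omega^j$.

Write $\mathrm{Nm}(f)=\prod_i\sigma^if$ and $\nu=\mathrm{Nm}(x_0)$.

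**Lemma 4.2.**

(a) *We have $\hat H^*(C,R)=k[[\nu]]\otimes\hat H^*(C,\mathbb F_p)$. In particular, $\hat H^0(C,R)\to\bar R$ is injective, with image $k[[x^p]]$.*

(b) *The module $\tilde\Omega^j$ is Tate acyclic if $p\nmid j$.*

(c) *The map $d:\Omega^p\to\tilde B^{p+1}$ is zero on $\hat H^*(C,-)$.*

*Proof.* Let $R_0$ be the weight zero part of $k[x_i,w_i^{\pm1}]$. By Lemma 4.1, $R$ is its completion at a $C$-fixed point. The uncompleted versions of all the modules above are finite over $(R_0^p)^C$, where $R_0^p$ is the subring of $p$-th powers. All the maps are linear over this ring, and completion is a flat base change. So it suffices to compute before completion.

Grade forms by their multidegree in the $x_i$ and $w_i$. The group $C$ permutes the multidegrees, and free orbits contribute nothing to Tate cohomology. In weight zero, the only fixed multidegrees are those of $\nu^m$ for $m\ge0$. This proves (a).

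Let $V_x$ and $V_w$ be the spans of the $d\log x_i$ and of the $d\log w_i$. Both are regular representations of $C$. Their $i$-th exterior powers are free $k[C]$-modules for $0<i<p$.

In the multidegree of $\nu^m$, the module $\tilde\Omega^j$ is $\nu^m\bigwedge^j(V_x\oplus V_w)$ if $m>0$, and is $\bigwedge^jV_w$ if $m=0$. This proves (b).

In this multidegree, $d$ is multiplication by $m\epsilon$, where $\epsilon=\sum d\log x_i$. For (c) we may therefore assume $p\nmid m$. The component of $\tilde B^{p+1}$ is then
$$\bigoplus_{i=1}^p\nu^m\Big(\epsilon\wedge{\textstyle\bigwedge^{p-i}}V_x\Big)\otimes{\textstyle\bigwedge^i}V_w .$$
The component of $\Omega^p$ is $\nu^m\bigwedge^p(V_x\oplus V_w')$, where $V'_w=\ker(\iota|V_w)$ has dimension $p-1$. Its image under $d$ lies in the summands with $1\le i\le p-1$, and these are free. ∎

## 5. From functions to local cohomology

**Proposition 5.1.** *If $\mathcal T(\mathfrak m)=0$, then $F$ is bijective on $\mathcal T(R)$ and on $\mathcal T(H^e_{\mathfrak m}(R))$.*

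*Proof.* The first claim follows from $R=k\oplus\mathfrak m$.

Let $\mathrm{Car}$ be the Cartier operator and let $\mathrm{inc}$ denote the inclusion of closed forms. There are equivariant exact sequences
$$0\to Z^j\xrightarrow{\rm inc}\Omega^j\xrightarrow{d}B^{j+1}\to0,\qquad 0\to B^j\to Z^j\xrightarrow{\rm Car}\Omega^j\to0,\tag{3}$$
and the same sequences with tildes. For $X=\Omega,Z,B$ there are also exact sequences
$$0\to X^j\to\tilde X^j\xrightarrow{\iota}X^{j-1}\to0.\tag{4}$$

Let $\delta_X:\mathrm{Tate}(X^{j-1})\to\mathrm{Tate}(X^j)[1]$ be the connecting maps of (4). Both $\mathrm{inc}$ and $\mathrm{Car}$ commute with $\iota$, so they intertwine $\delta_Z$ and $\delta_\Omega$. By Lemma 4.2(b), $\delta_\Omega$ is an isomorphism in $D(\Lambda(\Gamma))$ whenever $p\nmid j$.

*Step 1: $\mathcal T(B^p)=0$.* We have $B^1\cong\mathfrak m/F\mathfrak m$, so $\mathcal T(B^1)=0$. Thus both $\mathrm{inc}$ and $\mathrm{Car}$ are bijections $\mathcal T(Z^0)\to\mathcal T(\Omega^0)$.

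Suppose $\mathcal T(B^j)=0$ with $1\le j<p$. Then $\mathrm{Car}$ is bijective on $\mathcal T(Z^j)$. The identity $\mathrm{Car}\,\delta_Z^j=\delta_\Omega^j\,\mathrm{Car}$ shows that $\delta_Z^j:\mathcal T(Z^0)\to\mathcal T(Z^j)$ is bijective. The identity $\mathrm{inc}\,\delta_Z^j=\delta_\Omega^j\,\mathrm{inc}$ then shows that $\mathrm{inc}$ is bijective on $\mathcal T(Z^j)$. Hence $\mathcal T(B^{j+1})=0$.

*Step 2: $\mathcal T(B^e)=0$.* Put
$$\alpha=\delta_\Omega^{p-1}:\mathcal T(\Omega^p)\xrightarrow{\ \sim\ }\mathcal T(\Omega^e),\qquad \beta=\delta_Z^{p-1}:\mathcal T(Z^p)\to\mathcal T(Z^e)=\mathcal T(\Omega^e).$$
Then $\beta=\alpha\circ\mathrm{inc}$. By Step 1, $\mathrm{Car}\circ\beta=\alpha\circ\mathrm{Car}$ is bijective. So $\beta$ is injective, and (3) gives
$$\mathcal T(\Omega^e)=\operatorname{im}\beta\oplus\mathcal T(B^e).$$

It also follows that $\mathrm{inc}$ is injective on $\mathcal T(Z^p)$. Hence $d:\mathcal T(\Omega^p)\to\mathcal T(B^{p+1})$ is surjective, with kernel $\alpha^{-1}(\operatorname{im}\beta)$. By (4) and Step 1, $\mathcal T(B^{p+1})\cong\mathcal T(\tilde B^{p+1})$. Therefore the composite
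$$\mathcal T(B^e)\to\mathcal T(\Omega^e)\xrightarrow{\alpha^{-1}}\mathcal T(\Omega^p)\xrightarrow{d}\mathcal T(\tilde B^{p+1})\tag{5}$$
is bijective. It is induced by a morphism of Tate complexes in $D(\Lambda(\Gamma))$. That morphism is zero on cohomology, by Lemma 4.2(c).

For $p<j<2p$, Lemma 4.2(b) and (3) give
$$\mathrm{Tate}(\tilde B^j)\simeq\mathrm{Tate}(\tilde Z^j)\simeq\mathrm{Tate}(\tilde B^{j+1})[-1].$$
Also $\iota:\tilde B^{2p}\to B^e$ is an isomorphism, since $B^{2p}=0$. So $\mathrm{Tate}(\tilde B^{p+1})$ is a shift of $\mathrm{Tate}(B^e)$. Lemma 3.1(b), applied to (5), gives $\mathcal T(B^e)=0$.

*Step 3.* The residue pairing, followed by the trace to $\mathbb F_p$, identifies $\Omega^e$ with $H^e_{\mathfrak m}(R)^\vee$. This pairing is independent of coordinates, and it makes $\mathrm{Car}$ adjoint to $F$. Dualizing (3) gives an equivariant exact sequence
$$0\to H^e_{\mathfrak m}(R)\xrightarrow{F}H^e_{\mathfrak m}(R)\to(B^e)^\vee\to0.$$
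Step 2 and Lemma 3.1(a) finish the proof. ∎

## 6. Passage to the height $p$ stratum

**Module structures.** The modules used from now on need not be profinite or discrete. Each is built by filtered colimits and inverse limits from finitely generated $R$-modules with continuous semilinear action. The maps, including $F$, are built from continuous equivariant maps. So they are modules and linear maps over $\Lambda(C\times\Gamma)$.

For localizations this holds because we invert $u_h$ only on $I_h$-power torsion modules, and $I_h$ and $I_{h+1}$ are invariant. Completions are inverse limits of such modules.

It also holds for finite covers defined by moduli problems for $\mathcal G$. The group action and its lift to $\mathcal G$ are defined over the ring of continuous $R$-valued functions on the group. By base change, the orbit of any function on such a cover lies in a finitely generated $R$-module and varies continuously.

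Put $S=(R/I_p)[u_p^{-1}]$ and $L=k((x))$. By (2) there is a surjection $S\to L$. Let $\mathfrak q$ be its kernel, and let $\hat S$ be the $\mathfrak q$-adic completion of $S$. Also put
$$\hat R=\varprojlim_j\,(R/I_p^j)[u_p^{-1}].$$

**Lemma 6.1.** *The map $\hat R\to\hat S$ is an isomorphism on $\hat H^*(C,-)$.*

*Proof.* We show that restriction to $L$ identifies both Tate cohomologies with $k((x^p))\otimes\hat H^*(C,\mathbb F_p)$.

The ring $\hat R$ is obtained from $R$ by inverting $\mathrm{Nm}(u_p)$ and completing at the elements $\mathrm{Nm}(u_h)$ for $h<p$. This is a flat base change over $R^C$. By (2) and Lemma 4.2(a), the class of $\mathrm{Nm}(u_p)$ in $k[[\nu]]$ is a nonzero nonunit, and the other norms have class zero. This gives the claim for $\hat R$.

Next, $\mathfrak q$ is generated by the elements $\sigma f-f$. Indeed, modulo these elements, $\gamma$ lifts to an automorphism of the formal group whose derivative $\lambda$ satisfies $\lambda^p=1$. This automorphism commutes with $[p](X)=u_pX^{p^p}+\cdots$, so $\lambda=\lambda^{p^p}=1$. Thus the remaining equation defining $\bar R$ holds automatically.

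The module $\Omega^1_S$ of continuous differentials is free of rank $p$. By the previous paragraph, the $C$-coinvariants of $\Omega^1_S\otimes L$ are $L\,dx$. By Nakayama's lemma, $dx_0,\dots,dx_{p-1}$ form a basis of $\Omega^1_S\otimes L$. So the $p-1$ elements $x_i-x_0$ are regular parameters at $\mathfrak q$.

It follows that $\hat S$ is the completed local ring of $k[[x_0,\dots,x_{p-1}]]$ at the prime $(x_i-x_0)_i$. The monomial calculation of Lemma 4.2(a), followed by flat base change, gives the claim for $\hat S$. ∎

**Proposition 6.2.** *If $\mathcal T(\mathfrak m)=0$, then $F$ is bijective on $\mathcal T(\hat S)$.*

*Proof.* Use the chromatic resolution of Miller–Ravenel–Wilson [MRW]:
$$N^1=R,\qquad M^h=N^h[u_h^{-1}],\qquad 0\to N^h\to M^h\to N^{h+1}\to0\quad(1\le h\le e).$$
These sequences are compatible with $G$ and with $F$, and $N^{e+1}=H^e_{\mathfrak m}(R)$.

We claim that $M^h$ is Tate acyclic for $h\ne p$. Its Tate cohomology is a module over $\hat H^0(C,R)=k[[\nu]]$, and $\mathrm{Nm}(u_h)$ acts on it invertibly.

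- If $h<p$, the class of $\mathrm{Nm}(u_h)$ is zero.
- If $h>p$, the nonzero class of $\mathrm{Nm}(u_p)$ acts locally nilpotently. Hence so does every element of the maximal ideal of $k[[\nu]]$, including the class of $\mathrm{Nm}(u_h)$.

This proves the claim. Consequently $\mathcal T(N^p)\cong\mathcal T(R)$ and $\mathcal T(N^{p+1})\cong\mathcal T(H^e_{\mathfrak m}(R))$, compatibly with $F$. By Proposition 5.1 and the five lemma, $F$ is bijective on $\mathcal T(M^p)$.

Now tensor the sequences for $h<p$ with the flat $R$-algebra $\hat R$. The modules $M^h\otimes_R\hat R$ are Tate acyclic for the same reason as before, and $N^p\otimes_R\hat R=M^p$. So $\mathcal T(\hat R)\cong\mathcal T(M^p)$, compatibly with $F$. Apply Lemma 6.1. ∎

## 7. Frobenius is not bijective on the stratum

**Proposition 7.1.** *The map $F$ is not bijective on $\mathcal T(\hat S)$.*

We first describe the perfection of $\hat S$ as a torsor, in the manner familiar from Igusa varieties [HT], [CS].

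### 7.1. The perfection as a torsor

Regard $\mathcal G$ as a $p$-divisible group over $\operatorname{Spec}R$. Over $S$ there is an exact sequence
$$0\to\mathcal G^0\to\mathcal G\to\mathcal G^{\rm et}\to0,$$
whose connected and étale parts both have height $p$. Let $\operatorname{Spec}\Pi_m$ be the scheme of splittings of $\mathcal G[p^m]\to\mathcal G^{\rm et}[p^m]$. Put $q=p^{pm}$.

**Lemma 7.2.** $\Pi_m=S^{1/q}$.

*Proof.* The scheme of splittings is a torsor under $\mathrm{Hom}(\mathcal G^{\rm et}[p^m],\mathcal G^0[p^m])$. This group has order $q^p$ and is killed by the $q$-power Frobenius. So $\Pi_m$ has rank $q^p$ over $S$, and its $q$-th powers lie in $S$. The ring $S^{1/q}$ also has rank $q^p$. It therefore suffices to show that $\Pi_m$ is regular: it is then a normal subring of $S^{1/q}$ with the same fraction field.

By Drinfeld [Dr, §4], the finite $E_0$-algebra classifying Drinfeld bases of level $p^m$ is regular. The coordinates $\theta_1,\dots,\theta_{2p}$ of the universal basis are regular parameters. Set $\theta_1=\dots=\theta_p=0$ and invert $u_p$. The resulting ring is regular. It is an $S$-algebra, because the origin now has multiplicity at least $p^p$ in $\mathcal G[p]$.

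This ring classifies homomorphisms $\psi:(\mathbb Z/p^m)^p\to\mathcal G[p^m]$ that induce an isomorphism onto $\mathcal G^{\rm et}[p^m]$. In one direction, invertibility of $u_p$ makes the last $p$ basis vectors independent at every geometric point. Conversely, given $\psi$, the scheme $\mathcal G[p^m]$ is the disjoint union of the translates of $\mathcal G^0[p^m]=q[0]$ by the values of $\psi$. So $(0,\psi)$ is a Drinfeld basis.

This regular ring is thus a finite étale cover of $\Pi_m$, and so $\Pi_m$ is regular. ∎

Let $\mathbb H$ be the Honda formal group of height $p$ over $k$. Choose an embedding $\mathcal O_K\subset\mathrm{End}(\mathbb H)$. Let
$$T=\varprojlim_m\mathbb H[p^m]$$
be its Tate module, regarded as an affine group scheme over $k$.

Over $L$, the group $\mathcal G$ carries an action of $\mathcal O_K$. Pairs of $\mathcal O_K$-linear isomorphisms
$$\mathbb H\cong\mathcal G^0_L,\qquad K/\mathcal O_K\cong\mathcal G_L^{\rm et}$$
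form a pro-étale torsor under $\mathcal O_K^\times\times\mathcal O_K^\times$. Here we use that formal $\mathcal O_K$-modules of $\mathcal O_K$-height one become isomorphic over a separable closure.

This torsor lifts uniquely to the complete local ring $\hat S$. The two tautological isomorphisms also lift uniquely, as isomorphisms of $p$-divisible groups. This is because the schemes of such isomorphisms are inverse limits of finite étale schemes; for the connected part this is Lazard's theorem on formal groups of constant height.

Divide the lifted torsor by the diagonal $\mathbb Z_p^\times$. We get a torsor $\operatorname{Spec}S_\infty\to\operatorname{Spec}\hat S$ under
$$J=(\mathcal O_K^\times\times\mathcal O_K^\times)/\mathbb Z_p^\times=\mu\times J'.$$
Here $\mu=\mu_{p-1}\times1$, and $J'$ is pro-$p$.

The group $\mathcal O_{D'}^\times$ acts on $S_\infty$ by transport of structure, commuting with $J$. An element $z\in\mathcal O_K^\times$ acts trivially on $L$, and it acts on $L_\infty=S_\infty/\mathfrak qS_\infty$ as $(z,z)\in J$. In particular $\mathbb Z_p^\times$ acts trivially on both $\hat S$ and $L_\infty$, hence on $S_\infty$. So $C\times\Gamma$ acts on $S_\infty$.

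**We change the action of $\sigma$ on $S_\infty$ by composing it with $(\gamma,\gamma)^{-1}\in J$.** This element of $J$ has order $p$. The new action of $C\times\Gamma$ still extends the action on $\hat S$ and still commutes with $J$. Now $C$ acts trivially on $L_\infty$.

The diagonal $\mathbb Z_p^\times$ acts trivially on $\mathrm{Hom}(K/\mathcal O_K,\mathbb H)$. So over $S_\infty$ we have
$$\mathrm{Hom}(\mathcal G^{\rm et},\mathcal G^0)=\mathrm{Hom}_{\mathbb Z_p}(\mathcal O_K,T)\cong T^p,\qquad f\mapsto\big(\gamma^{-i}f(\gamma^i)\big)_{i\in\mathbb Z/p}.$$
Conjugation by $\gamma$ permutes the $p$ factors cyclically.

Taking $q$-th roots commutes with completion of $S$ and with étale base change. Lemma 7.2 therefore gives the following description.

> The perfection $\Pi=S_\infty^{1/p^\infty}$ is the coordinate ring of a $T^p$-torsor over $S_\infty$. Its quotient $\mathbb H[p^m]^p$-torsor has coordinate ring $S_\infty^{1/q}$. The action of $T^p$ commutes with $\Gamma$. It is normalized by $C$ through cyclic permutation, and by $\mu$ through scalar multiplication.

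**Lemma 7.3.** *We have $\mathcal T(\Pi)^\mu\neq0$. If $F$ is bijective on $\mathcal T(\hat S)$, then $\mathcal T(S_\infty)^\mu\to\mathcal T(\Pi)^\mu$ is bijective.*

*Proof.* For the first claim, apply Lemma 3.1(c) to the composite $\mathbb F_p\to\Pi\to L_\infty^{1/p^\infty}$.

For the second, $S_\infty^\mu$ is a union of torsors $S'$ under finite $p$-groups $\bar J$. The functor $V\mapsto(S'\otimes_{\mathbb F_p}V)^{\bar J}$ is exact and is compatible with $F$ and with $C\times\Gamma$. Applied to a composition series of $\mathbb F_p[\bar J]$, it gives a filtration of $S'$ with all quotients equal to $\hat S$.

Hence $F$ is bijective on each $\mathcal T(S')$, and so on $\mathcal T(S_\infty)^\mu$. Finally, $\Pi$ is the colimit of $S_\infty$ along $F$. ∎

### 7.2. A cohomological functor on representations of $T$

For a bounded complex $V$ of representations of $T$ over $k$, define
$$h(V)=\mathcal T\big((\Pi\otimes_kV^{\otimes p})^{T^p}\big).$$
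Here $T^p$ acts factorwise on $V^{\otimes p}$, and $C$ permutes the factors with the Koszul sign rule.

This is Steenrod's construction, and it is cohomological by the usual argument (compare [NS, Proposition III.1.1]). Indeed, the functor $(\Pi\otimes-)^{T^p}$ is exact by faithfully flat descent. A short exact sequence $0\to V'\to V\to V''\to0$ gives a natural filtration of $V^{\otimes p}$. Its two end terms are $V'^{\otimes p}$ and $V''^{\otimes p}$. Its other quotients are sums of pieces permuted freely by $C$, so they yield Tate acyclic complexes.

Thus $h$ has natural long exact sequences. It preserves quasi-isomorphisms, zero maps and finite direct sums. It is unchanged by shifts, apart from its grading.

If $V$ is a complex of $T\rtimes\mu$-representations, then $\mu$ acts on $h(V)$. For a character $\chi:\mu\to\mathbb F_p^\times$ we have $h(V\otimes\chi)=h(V)\otimes\chi$, because $\chi^p=\chi$.

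Let $\mathcal E=\mathcal O(T)=\bigcup_m\mathcal O(\mathbb H[p^m])$ be the regular representation. The torsor description gives
$$h(k)=\mathcal T(S_\infty),\qquad h\big(\mathcal O(\mathbb H[p^m])\big)=\mathcal T(S_\infty^{1/q}),\qquad h(\mathcal E)=\mathcal T(\Pi),\tag{6}$$
compatibly with the inclusions.

Put $r=p-1$. The dual $p$-divisible group of $\mathbb H$ is connected of dimension $r$. By Cartier duality, $\mathcal E$ is the continuous dual of its coordinate ring $k[[y_1,\dots,y_r]]$. Representations of $T$ are the same as $(y_1,\dots,y_r)$-power torsion modules over this ring.

The group $\mu$ acts by scalars on the cotangent space. So we may choose the $y_i$ to be eigenvectors with a common faithful character. They then give $T\rtimes\mu$-equivariant maps
$$y_i:\mathcal E\to\mathcal E\otimes\chi,$$
where $\chi$ has order exactly $r$.

### 7.3. Proof of Proposition 7.1

Suppose that $F$ is bijective on $\mathcal T(\hat S)$. By Lemma 7.3,
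$$h(k)^\mu\xrightarrow{\ \sim\ }h(\mathcal E)^\mu\ne0.\tag{7}$$

*Step 1: each $y_i^r$ induces zero on $h(\mathcal E)$.* The map $y_i$ kills $k\subset\mathcal E$. So by (7), $h(y_i)$ kills $h(\mathcal E)^\mu$. It also shifts $\mu$-eigenspaces by a generator of the character group. Any eigenvector therefore reaches $h(\mathcal E)^\mu$ after at most $r-1$ applications of $h(y_i)$, and the next application kills it.

*Step 2: the map $h(k)\to h(\mathcal E)$ is surjective.* Put $\ell_i=2^{i-1}r$ and $\mathcal E_0=\mathcal E$. Define $\mathcal E_i$ by the sequences
$$0\to\mathcal E_i\to\mathcal E_{i-1}\xrightarrow{y_i^{\ell_i}}\mathcal E_{i-1}\to0\qquad(1\le i\le r).$$
These are exact because the $y_i^{\ell_i}$ form a regular sequence.

Suppose that every $y_j^{\ell_i}$ induces zero on $h(\mathcal E_{i-1})$, as Step 1 shows for $i=1$. Then the long exact sequence breaks into short exact sequences
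$$0\to h(\mathcal E_{i-1})\to h(\mathcal E_i)\to h(\mathcal E_{i-1})\to0.$$
By naturality, every $y_j^{2\ell_i}$ induces zero on $h(\mathcal E_i)$. By induction, $h(\mathcal E_r)\to h(\mathcal E)$ is surjective.

The representation $\mathcal E_r$ is finite-dimensional, so it lies in some $\mathcal O(\mathbb H[p^m])$. By (6), $\mathcal T(S_\infty^{1/q})\to\mathcal T(\Pi)$ is surjective. The $q$-th power map is an equivariant automorphism of $\Pi$ that carries $S_\infty^{1/q}$ onto $S_\infty$. So $\mathcal T(S_\infty)\to\mathcal T(\Pi)$ is surjective.

*Step 3: the map in (7) has a nonzero kernel.* Let $v_1,\dots,v_r$ be a basis of $\chi^{\oplus r}$. The Koszul complex
$$\mathcal K^a=\mathcal E\otimes{\textstyle\bigwedge^a}(\chi^{\oplus r}),\qquad d=\sum_iy_i\otimes(v_i\wedge-),$$
is a $T\rtimes\mu$-equivariant resolution of $k$. By Step 2, $h(\mathcal K)\to h(\mathcal K^0)$ is surjective.

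Let $\mathcal K^{\ge a}$ be the subcomplex of terms of degree at least $a$. For a subset $I\subset\{1,\dots,r\}$ of size $a$, right multiplication by $v_I=\bigwedge_{i\in I}v_i$ is a $T$-equivariant chain map from a shift of $\mathcal K$ to $\mathcal K^{\ge a}$. In degree $a$ it is the inclusion of the summand $\mathcal Ev_I\subset\mathcal K^a$. Using all such $I$, we see that
$$h(\mathcal K^{\ge a})\to h(\mathcal K^a[-a])$$
is surjective. Hence $h(\mathcal K^{\ge a+1})\to h(\mathcal K^{\ge a})$ is injective for every $a$.

Composing these maps gives a $\mu$-equivariant injection
$$h(\mathcal K^r[-r])\hookrightarrow h(\mathcal K)=h(k).$$
Since $r\geq1$, its image maps to zero in $h(\mathcal K^0)=h(\mathcal E)$.

But $\mathcal K^r=\mathcal E\otimes\chi^r=\mathcal E$. So the $\mu$-invariants of the source form a copy of the nonzero group $h(\mathcal E)^\mu$. This contradicts the injectivity in (7). ∎

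## 8. Proof of Theorem B

If Theorem B failed, Proposition 3.2 would give $\mathcal T(\mathfrak m)=0$. By Proposition 6.2, $F$ would then be bijective on $\mathcal T(\hat S)$, contradicting Proposition 7.1. This proves Theorem B, and with it Theorem A. ∎

## References

- [B+] A. Beaudry, N. Downey, C. McCranie, L. Meszar, A. Riddle, P. Rock, *Computations of orbits for the Lubin–Tate ring*, arXiv:1801.07559.
- [BCR] D. Benson, J. Carlson, G. Robinson, *On the vanishing of group cohomology*, J. Algebra 131 (1990), 40–73.
- [Be] D. Benson, *Cohomology of modules in the principal block of a finite group*, New York J. Math. 1 (1995), 196–205.
- [BGH] A. Beaudry, P. Goerss, H.-W. Henn, *Chromatic splitting for the $K(2)$-local sphere at $p=2$*, Geom. Topol. 26 (2022); arXiv:1712.08182.
- [BGHS] A. Beaudry, P. Goerss, M. Hopkins, V. Stojanoska, *Dualizing spheres for compact $p$-adic analytic groups and duality in chromatic homotopy*, Invent. Math. 229 (2022).
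- [BMR+] T. Barthel, L. Mann, R. Ray, T. Schlank, A. Senger, J. Weinstein, X. Zhou, *On the chromatic splitting conjecture in coheight 1*, arXiv:2611.27879.
- [BSSW] T. Barthel, T. Schlank, N. Stapleton, J. Weinstein, *On the rationalization of the $K(n)$-local sphere*, arXiv:2402.00960.
- [CS] A. Caraiani, P. Scholze, *On the generic part of the cohomology of compact unitary Shimura varieties*, Ann. of Math. 186 (2017).
- [Dr] V. Drinfeld, *Elliptic modules*, Math. USSR-Sb. 23 (1974).
- [Ev] L. Evens, *The cohomology ring of a finite group*, Trans. Amer. Math. Soc. 101 (1961).
- [GHM] P. Goerss, H.-W. Henn, M. Mahowald, *The rational homotopy of the $K(2)$-local sphere and the chromatic splitting conjecture for the prime 3 and level 2*, Doc. Math. 19 (2014).
- [HKM] H.-W. Henn, N. Karamanov, M. Mahowald, *The homotopy of the $K(2)$-local Moore spectrum at the prime 3 revisited*, Math. Z. 275 (2013).
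- [HT] M. Harris, R. Taylor, *The geometry and cohomology of some simple Shimura varieties*, Ann. of Math. Studies 151 (2001).
- [La] M. Lazard, *Groupes analytiques $p$-adiques*, Publ. Math. IHÉS 26 (1965).
- [MRW] H. Miller, D. Ravenel, W. S. Wilson, *Periodic phenomena in the Adams–Novikov spectral sequence*, Ann. of Math. 106 (1977).
- [NS] T. Nikolaus, P. Scholze, *On topological cyclic homology*, Acta Math. 221 (2018).
- [O] OpenAI, *A rational obstruction to strong chromatic splitting at height three* and *Counterexamples to weak chromatic splitting: sphere kernels and descent exponents*, preprints, September 2026, github.com/openai/math.
- [Q] D. Quillen, *The spectrum of an equivariant cohomology ring I, II*, Ann. of Math. 94 (1971).
- [SY] K. Shimomura, A. Yabe, *The homotopy groups $\pi_*(L_2S^0)$*, Topology 34 (1995).
- [Sy] P. Symonds, *The Tate–Farrell cohomology of the Morava stabilizer group $S_{p-1}$ with coefficients in $E_{p-1}$*, Contemp. Math. 346 (2004).
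- [TV] D. Treumann, A. Venkatesh, *Functoriality, Smith theory, and the Brauer homomorphism*, Ann. of Math. 183 (2016).
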